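\documentclass[11pt]{article}

\usepackage{fullpage}
\usepackage{amsthm}
\usepackage{amsmath, amssymb}
\usepackage[boxed]{algorithm}
\usepackage{algorithmic}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\card}[1]{\left|#1\right|}
\newcommand{\ceil}[1]{\left\lceil#1\right\rceil}
\newcommand{\mI}{\mathcal I}
\newcommand{\mS}{\mathcal S}
\newcommand{\mC}{\mathcal C}
\newcommand{\mF}{\mathcal F}
\newcommand{\mG}{\mathcal G}
\newcommand{\opt}{\mathsf{opt}}
\newcommand{\lp}{\mathsf{lp}}
\newcommand{\cost}{\mathsf{cost}}
\newcommand{\Add}{\mathsf{Add}}
\newcommand{\Swap}{\mathsf{Swap}}
\newenvironment{proofclaim}{\begin{trivlist}
    \item[\hskip\labelsep {\it Proof of Claim}.]}{\hfill $\square$\end{trivlist}}

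\begin{document}
\title{The Integrality Gap of $k$-Median is at Most $9/4$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the natural linear programming relaxation of metric $k$-median has integrality gap
at most $9/4$. The best published upper bound that we know of is $3$, from 2003, and the known
lower bound is $2$. The proof gives a deterministic algorithm that opens at most $k$ facilities,
pays at most $9/4+\epsilon$ times the LP value, and runs in time polynomial in the input size and
$1/\epsilon$. It has two components.

First, we design an ascending-price process in which the number of open facilities cannot jump past
$k$. When the process replaces one facility by another, clients may transfer their payments to the
new facility.

Second, we show that the payments form a dual solution that is feasible up to a factor $9/4$. Seen
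from any facility, clients that overpaid at different times occupy disjoint intervals of distances,
and we charge them by sampling a random distance.
\end{abstract}

\section{Introduction}

Imagine that you have picked sites for $k$ clinics and want to certify that no other choice would
spare the patients much travel. The usual certificate is the value of a linear program, and this
paper asks how far that value can be from the truth. Formally, an instance $\mI=(k,\mF,\mC,d)$ of
the $k$-median problem consists of an integer $k\geq1$, a set $\mF$ of facilities, a set $\mC$ of
clients, and a metric $d$ on $\mF\cup\mC$ (points may be co-located). We look for a set
$\mS\subseteq\mF$ of at most $k$ facilities minimizing $\cost(\mS)=\sum_{j\in\mC}d(j,\mS)$. We
write $\opt_\mI$ for the minimum and $\lp_\mI$ for the value of the natural relaxation, recalled in
Section~\ref{sec:prelim}. The \emph{integrality gap} is the supremum of $\opt_\mI/\lp_\mI$.

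At first, approximation algorithms and bounds on the gap advanced together. Charikar et
al.~\cite{CGTS} obtained a constant by LP rounding. Jain and Vazirani~\cite{JV} obtained $6$ by
putting a price on facilities, and Jain, Mahdian and Saberi~\cite{JMS} improved this to $4$.
Archer, Rajagopalan and Shmoys~\cite{ARS} showed that the gap is at most $3$. Their proof makes the
Jain--Vazirani algorithm continuous in the price by computing maximum independent sets, and so it
takes exponential time. Charikar and Li~\cite{CL} gave a polynomial-time rounding with factor
$3.25$. In the other direction, a star with $k+1$ leaves shows that the gap is at least $2$
(see~\cite{LS}).

The two questions were separated by Li and Svensson~\cite{LS}, who proved that an approximation
algorithm may as well open $k+O(1)$ facilities. Much has followed from this freedom. Cohen-Addad et
al.~\cite{CGLSS} (with a new reduction for $O(\log n)$ extra facilities) and Byrka et
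al.~\cite{BGHLWW} reached the ratio $2+\epsilon$. Buhai et al.~\cite{Bids,Stable} and Byrka et
al.~\cite{Byrka2} went below $2$, and a recent preprint of OpenAI~\cite{OAI} gives
$1+2/e+\epsilon$, which matches the hardness bound of~\cite{JMS}. These results do not bound the
integrality gap. Their LP-based parts open more than $k$ facilities, and the surplus is removed by
arguments that compare with $\opt_\mI$ and not with $\lp_\mI$. This cannot be avoided below $2$, and
it leaves the gap somewhere in $[2,3]$.

\subsection{Our Results}

We remove three quarters of this interval.

\begin{theorem}
\label{thm:main}
Every $k$-median instance $\mI$ satisfies $\opt_\mI\leq\frac94\lp_\mI$. Moreover, there is a
deterministic algorithm which, given $\mI$ and $\epsilon>0$, opens at most $k$ facilities at cost
at most $(\frac94+\epsilon)\lp_\mI$, in time polynomial in the input size and $1/\epsilon$.
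\end{theorem}

The guarantee also holds for all clients simultaneously.

\begin{corollary}
\label{cor:lottery}
For every feasible fractional solution there is a distribution over sets of at most $k$ facilities
under which the expected connection cost of each client is at most $9/4$ times its fractional
connection cost.
\end{corollary}

Indeed, by duplicating clients, Theorem~\ref{thm:main} holds with arbitrary nonnegative client
weights, and the corollary follows from the minimax theorem.

Our result falls short of determining the gap, which we believe to be $2$. Nor do we settle the
question of Li and Svensson~\cite{LS} about the worst ratio to $\lp_\mI$ when $k+1$ facilities may be
opened. By their lower bound and Theorem~\ref{thm:main}, that ratio lies in $[1+2/e,\,9/4]$. As an
approximation of $\opt_\mI$, our algorithm is weaker than those of
\cite{CGLSS,BGHLWW,Bids,Byrka2,OAI}. What is new is the comparison with the LP when no extra
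facility is allowed.

\subsection{Preliminaries}
\label{sec:prelim}

We write $n=\card{\mC}$ and $z_+=\max\set{z,0}$. The natural relaxation is
\[
\lp_\mI=\min\Big\{\sum_{i\in\mF,j\in\mC}d(i,j)x_{ij}\ :\ \sum_{i\in\mF}y_i\leq k,\quad
\sum_{i\in\mF}x_{ij}=1\ \ \forall j,\quad 0\leq x_{ij}\leq y_i\leq1\ \ \forall i,j\Big\}.
\]
We use weak duality in the following form.

\begin{lemma}
\label{lem:duality}
Let $\gamma,\mu\geq0$ and $\alpha\in\mathbb R^{\mC}$. If
$\sum_{j\in\mC}(\alpha_j-\gamma d(i,j))_+\leq\mu$ for every $i\in\mF$, then
$\sum_j\alpha_j\leq\gamma\,\lp_\mI+k\mu$.
\end{lemma}
\begin{proof}
For an optimal $(x,y)$, we have
$\sum_j\alpha_j-\gamma\,\lp_\mI=\sum_{i,j}x_{ij}(\alpha_j-\gamma d(i,j))\leq\sum_iy_i\mu\leq k\mu$.
\end{proof}

Theorem~\ref{thm:main} follows from its version for integer distances.

\begin{theorem}
\label{thm:integer}
Suppose that $k<\card{\mF}$ and that all distances lie in $\set{0,1,\dots,\Delta}$. Then a set
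$\mS$ of $k$ facilities with $\cost(\mS)\leq\frac94\lp_\mI+k(2n+1)$ can be found deterministically
in time polynomial in $n$, $\card\mF$ and $\Delta$.
\end{theorem}

\paragraph{Proof of Theorem~\ref{thm:main}.}
If $k\geq\card\mF$, open everything. Otherwise compute $\lp_\mI$. If it is zero, every client has a
unit of opening at its own location, so there are at most $k$ client locations and we open a
facility at each. Assume now that $\lp_\mI>0$ and $\epsilon<3/4$. Let
$\rho=\epsilon\,\lp_\mI/(k(2n+1)+3n)$ and replace each distance $d$ by
$\ceil{\min\set{d,3\lp_\mI}/\rho}$. The result is an integer metric with $\Delta=O(kn/\epsilon)$
and LP value at most $\lp_\mI/\rho+n$. The set given by Theorem~\ref{thm:integer} thus satisfies
\[
\sum_{j\in\mC}\min\set{d(j,\mS),3\lp_\mI}\leq\tfrac94\lp_\mI+\rho\left(\tfrac94n+k(2n+1)\right)
\leq\left(\tfrac94+\epsilon\right)\lp_\mI<3\lp_\mI .
\]
So no term on the left is truncated, and the sum is $\cost(\mS)$. Letting $\epsilon\to0$ bounds the
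integrality gap. \hfill$\square$

\subsection{Overview of the Algorithm}

As in~\cite{JV}, each facility has a price $\lambda$ that the clients must pay. We begin with all
facilities open and raise the price slowly. We close the underpaid facilities one at a time, and
after each closing we \emph{stabilize} the solution by moves that never decrease its size. Hence we
arrive at a stable solution with exactly $k$ facilities. Reaching $k$ by a gradual change of price
is the strategy of Archer et al.~\cite{ARS} and Ahmadian et al.~\cite{ANSW}, and a related walk
between solutions appears in~\cite{CGLSS}. Our rule for adding a facility is a variant of the
greedy algorithm of~\cite{JMS}. Variants with modified bids were used in~\cite{Kmeans,Bids}.

Each client ends up with a value $\alpha_j$ that covers its connection cost and its payments. We
need to show, for every facility $i$, that $\sum_j(\alpha_j-\frac94d(i,j))_+$ is at most
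$\lambda$, up to a rounding error. The analysis of~\cite{JMS} does not survive closings, since a
payment may have been made in the presence of facilities that are now gone. We replace it by two
ideas.

The first is to limit payments. A client at distance $D$ from the open facilities pays at most
$D-2e$ to a new facility at distance $e$. Its value is then at most $D-e$. By the triangle
inequality, this exceeds $2d(i,j)$ only if the new facility is closer to $i$ than all facilities
open at that time. More precisely, the excess $\alpha_j-2d(i,j)$ is the length of an interval of
distances from $i$, and clients that started paying at different times have disjoint intervals.

The second is a swap that replaces an open facility $s$ by a facility $i$ and lets the clients of
$s$ transfer their payments. If no such swap is affordable, we get a bound on the excess of the
non-paying clients \emph{together with} one group of paying clients. We cannot treat all groups at
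once, because that would close several facilities and might skip $k$. However, their intervals are
disjoint, so we can pick a group by sampling a random distance. Long intervals are likely to be
hit, and short ones are paid for by the difference between $2$ and $9/4$.

Section~\ref{sec:process} describes the process and Section~\ref{sec:dual} proves dual feasibility.

\section{Reaching exactly $k$ facilities by raising the price}
\label{sec:process}

In this section we prove Theorem~\ref{thm:integer}, except for one lemma. The algorithm maintains
a nonempty set $\mS$ of open facilities and an integer price $\lambda\geq1$. Each $s\in\mS$ has a
\emph{label} $c_s\in\set{0,\dots,\Delta}$. We write $D_j=d(j,\mS)$.

Each client is \emph{free} or \emph{bound}. A free client pays nothing, and its \emph{value} is
$\alpha_j=D_j$. A bound client $j$ has
\begin{itemize}
\item a \emph{stamp}, which is the move at which it last became bound;
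\item a \emph{radius} $e_j$ and a \emph{value} $\alpha_j\geq e_j$;
\item if $\alpha_j>e_j$, a \emph{home} facility in $\mS$, to which it pays $\alpha_j-e_j$;
\item \emph{side payments} $q_{js}\geq0$ to the facilities $s\in\mS$.
\end{itemize}
The \emph{balance} of an open facility is the sum of all payments it receives. To \emph{close} $s$,
we remove it from $\mS$ and cancel these payments. A client whose home is $s$ is left without a
home and sets $\alpha_j:=e_j$. A bound client with no positive payment left becomes free.

Facilities are opened by two kinds of moves. In both, $i\notin\mS$, the number $c$ belongs to
$\set{0,\dots,\Delta}$, and all quantities refer to the state just before the move.

\begin{description}
\item[$\Add(i,c)$.] A free client $j$ proposes the radius $e_j'=d(i,j)$ and the value
$\alpha_j'=\min\set{c,D_j}-d(i,j)$.
\item[$\Swap(s,i,c)$,] where $s\in\mS$ and $c<c_s$. A free client $j$ proposes
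\[
e_j'=d(i,j),\qquad\alpha_j'=\min\set{c,\ D_j-d(i,j)},
\]
and a bound client $j$ whose home is $s$ proposes
\[
e_j'=\max\set{e_j,d(i,j)},\qquad\alpha_j'=\min\set{c,\ \alpha_j+e_j-e_j'}.
\]
\end{description}
A client with a proposal makes the \emph{home offer} $(\alpha'_j-e'_j)_+$. In addition, in both
moves, every bound client makes the \emph{side offer} $(\min\set{c,D_j}-d(i,j))_+$. The move is
\emph{affordable} if all offers add up to at least $\lambda$.

To execute a move, we open $i$ with label $c$. Side offers become side payments to $i$. Each client
with a positive home offer adopts its proposed radius and value and takes $i$ as its home. If it was
free, it becomes bound and this move is its stamp. If it was bound, it keeps its stamp. In a swap,
we then close $s$.

\begin{algorithm}[ht]
\caption{Opening exactly $k$ facilities.}
\label{alg:main}
\begin{algorithmic}[1]
\STATE $\mS:=\mF$ and $\lambda:=1$; all labels are $\Delta$ and all clients are free
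\WHILE{$\card{\mS}>k$}
\IF{every open facility has balance at least $\lambda$}
\STATE $\lambda:=\lambda+1$
\ELSE
\STATE close one facility whose balance is less than $\lambda$ \label{line:close}
\WHILE{some move is affordable}
\STATE if an $\Add$ is affordable, execute an affordable $\Add$ with the smallest $c$;\\
otherwise execute an affordable $\Swap$ with the smallest $c$
\ENDWHILE
\ENDIF
\ENDWHILE
\RETURN $\mS$
\end{algorithmic}
\end{algorithm}

The first lemma collects the invariants of Algorithm~\ref{alg:main}. It is proved in
Section~\ref{sec:invariants}.

\begin{lemma}
\label{lem:invariants}
The following hold throughout Algorithm~\ref{alg:main}.
\begin{enumerate}[(a)]
\item Every open facility has balance between $\lambda-1$ and $\lambda+2n$.
\item Every bound client satisfies $D_j+\sum_sq_{js}\leq e_j$. If its home is $s$, then
$\alpha_j\leq c_s$.
\item While a client stays bound, $e_j$ does not decrease and $\alpha_j+e_j$ does not increase.
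Clients that have the same stamp and have a home all have the same home.
\item For each executed move there is a number $c^*$ such that, with the distances $D_j$ taken just
before the move,
\[
\sum_{j\in\mC}\big(\min\set{c^*,D_j}-2d(i,j)\big)_+\leq\lambda+n\qquad\text{for all }i\in\mF,
\]
and each client that becomes bound in this move gets $\alpha_j+e_j\leq\min\set{c^*,D_j}$.
\end{enumerate}
The algorithm stops after polynomially many steps in $n,\card\mF,\Delta$. At that point
$\card\mS=k$ and no move is affordable.
\end{lemma}

The second lemma is the subject of Section~\ref{sec:dual}.

\begin{lemma}
\label{lem:feasible}
When Algorithm~\ref{alg:main} stops, $\sum_{j\in\mC}\big(\alpha_j-\frac94d(i,j)\big)_+\leq\lambda+2n$
for every $i\in\mF$.
\end{lemma}

We first derive the theorem from these two lemmas.

\paragraph{Proof of Theorem~\ref{thm:integer}.}
By Lemma~\ref{lem:invariants}(b), the connection cost and the payments of a bound client add up to
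at most $e_j+(\alpha_j-e_j)=\alpha_j$. The same bound is trivial for a free client. Hence
Lemmas~\ref{lem:invariants}(a), \ref{lem:feasible} and~\ref{lem:duality} give
\[
\cost(\mS)+k(\lambda-1)\leq\sum_{j\in\mC}\alpha_j\leq\tfrac94\lp_\mI+k(\lambda+2n),
\]
which is the required inequality. \hfill$\square$

\subsection{Proof of Lemma~\ref{lem:invariants}: invariants and termination}
\label{sec:invariants}

All offers are zero at $c=0$, and increasing $c$ by one increases each offer by at most one. A
client makes at most one offer in an $\Add$ and at most two in a $\Swap$.

For (a), the minimality of $c$ implies that a facility opened at price $\lambda$ starts with a
balance in $[\lambda,\lambda+2n]$. A payment is changed only when its recipient is closed, so the
balance stays fixed while the facility is open. The initial balances are $0=\lambda-1$, and the
price is raised only when all balances are at least $\lambda$.

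For (b), the proposals ensure that the home $s$ of a client satisfies $d(s,j)\leq e_j$ and
$\alpha_j\leq c_s$. We show by induction that
\begin{equation}
\label{eq:side}
d(s,j)+\sum_{s'\in\mS:\ d(s',j)\geq d(s,j)}q_{js'}\leq e_j\qquad\text{whenever }q_{js}>0 .
\end{equation}
This implies $D_j+\sum_sq_{js}\leq e_j$: if $j$ makes side payments, apply~\eqref{eq:side} to the
nearest recipient, and otherwise $j$ has a home. Inequality~\eqref{eq:side} is preserved when
payments are canceled or $e_j$ increases. A new side payment to $i$ requires $d(i,j)<D_j$, so it
does not enter the older inequalities. The inequality for $i$ itself follows from
$d(i,j)+q_{ji}\leq D_j$ and from (b) before the move.

Part (c) is immediate from the rules. Note that the clients bound by one move get a common home.
When that home is closed, each of them either follows the swap to the same new facility or remains
homeless for as long as it is bound.

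For (d), the sum is zero if $i\in\mS$, and otherwise it is at most the total offer for
$\Add(i,c^*)$. If the executed move is an $\Add$ with parameter $c$, take $c^*=c$ and use that no
$\Add$ is affordable at $c-1$. If it is a $\Swap$, take $c^*=\Delta$ and use that no $\Add$ is
affordable at all. In both cases the bound on $\alpha_j+e_j$ is read off from the proposal.

It remains to count the steps. Every move increases $\sum_{s\in\mS}(\Delta+1-c_s)$ by at least
one, so the inner loop makes at most $\card\mF(\Delta+1)$ moves. For each price,
Line~\ref{line:close} is executed at most $\card\mF$ times, since it never closes a facility opened
at that price. A client pays at most $\alpha_j\leq\Delta$ in total, so the price never exceeds
$n\Delta+1$. Finally, moves do not decrease $\card\mS$. So an iteration of the outer loop decreases
$\card\mS$ by at most one, and the algorithm stops with $\card\mS=k$, directly after an inner loop.

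\section{Obtaining a dual solution from the payments}
\label{sec:dual}

This section proves Lemma~\ref{lem:feasible}. We consider the final state and fix a facility $i$.
Let
\[
d_j=d(i,j),\qquad \delta=d(i,\mS),\qquad \mu=\lambda+2n .
\]
For a bound client $j$ define
\[
a_j=d_j+e_j,\qquad\tau_j=\alpha_j+e_j-d_j,\qquad g_j=\tau_j-a_j=\alpha_j-2d_j,\qquad
p_j=\alpha_j-e_j=g_j+3d_j-a_j .
\]
Thus $p_j\geq0$ is the home payment of $j$. Since $D_j\leq e_j$, we also have $a_j\geq\delta$.

\begin{definition}
A client $j$ is \emph{critical} if it is bound, $\alpha_j>\delta$ and $g_j>0$. Its \emph{interval}
is $(a_j,\tau_j]$. We let $\mG_r$ be the set of critical clients whose intervals contain $r$. We put
$\beta_j=(\delta-2d_j)_+$ if $j$ is critical, and $\beta_j=(\alpha_j-2d_j)_+$ otherwise.
\end{definition}

We derive three families of inequalities in Section~\ref{sec:three} and choose a convex combination
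of them in Section~\ref{sec:average}. The choice depends on $\delta$, and
Sections~\ref{sec:near} and~\ref{sec:far} analyze the two ranges of $\delta$.

\subsection{Three inequalities for each distance}
\label{sec:three}

We start with the inequality
\begin{equation}
\label{eq:base}
\sum_{j\in\mC}\beta_j\leq\mu .
\end{equation}
A free client has $\beta_j=(D_j-2d_j)_+$. A bound client has $\beta_j\leq(\delta-2d_j)_+$, and
since $D_j\geq\delta-d_j$, this is at most its side offer for any $c\geq\delta$. If $\delta=0$, all
$\beta_j$ vanish. Otherwise $i\notin\mS$, and~\eqref{eq:base} holds because $\Add(i,\Delta)$ is not
affordable.

If no client is critical, \eqref{eq:base} proves Lemma~\ref{lem:feasible}. So let $T$ be the
largest $\tau_j$ of a critical client. Note that $\delta<T$.

\begin{claim}
\label{claim:stamp}
For every $r$, all clients in $\mG_r$ have the same stamp.
\end{claim}
\begin{proofclaim}
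Let $j$ and $j'$ be critical, with the stamp of $j$ earlier. Just before $j'$ became bound, $j$ was
already bound. By Lemma~\ref{lem:invariants}(b,c), some open facility was then within distance
$e_j$ of $j$, and so within $d_{j'}+d_j+e_j$ of $j'$. Lemma~\ref{lem:invariants}(c,d) now gives
$\alpha_{j'}+e_{j'}\leq d_{j'}+d_j+e_j$. This says that $\tau_{j'}\leq a_j$, so the two intervals
are disjoint.
\end{proofclaim}

The three inequalities come from the payments, from the history, and from the swaps.

\begin{claim}
\label{claim:three}
For every $r\in(0,T]$,
\begin{align}
\sum_{j\in\mG_r}p_j&\leq\mu,\tag{$P_r$}\\
\sum_{j\in\mG_r}(\tau_j-d_j)+\sum_{j\notin\mG_r}(r-3d_j)_+&\leq\mu,\tag{$H_r$}\\
\sum_{j\in\mG_r}\min\set{p_j,\tau_j-d_j}+\sum_{j\in\mC}\beta_j&\leq\mu
\qquad\text{if }\delta>0.\tag{$S_r$}
\end{align}
All terms on the left are nonnegative.
\end{claim}
\begin{proofclaim}
Nonnegativity holds since $\tau_j-d_j=g_j+e_j$. By Claim~\ref{claim:stamp} and
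Lemma~\ref{lem:invariants}(c), the clients of $\mG_r$ with $p_j>0$ have a common home $s$. Its
balance is at most $\mu$, which gives $(P_r)$.

For $(H_r)$, take a critical client $j_0$ with $\tau_{j_0}\geq r$, choosing it in $\mG_r$ if that
set is nonempty. Apply Lemma~\ref{lem:invariants}(d) to the stamp of $j_0$, and write $D'_j$ for
the distances just before that move. The price then was at most the final price. We have
$\min\set{c^*,D'_{j_0}}\geq\tau_{j_0}+d_{j_0}\geq r+d_{j_0}$. By the triangle inequality,
$\min\set{c^*,D'_j}\geq r-d_j$ for every client $j$, so each term of the sum in (d) is at least
$(r-3d_j)_+$. A client $j\in\mG_r$ became bound in this same move. Its term is therefore at least
$\alpha_j+e_j-2d_j=\tau_j-d_j$.

If no client of $\mG_r$ has $p_j>0$, then $(S_r)$ is~\eqref{eq:base}. Otherwise their home $s$ has
$c_s>\delta$, by Lemma~\ref{lem:invariants}(b) and criticality. The move $\Swap(s,i,c_s-1)$ is not
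affordable, so its offers, evaluated at $c=c_s$ instead, add up to at most $\mu$. Let us look at
these offers. A free client has $D_j-d_j\leq\delta<c_s$ and thus offers exactly $\beta_j$. The side
offer of a bound client is at least $\beta_j$. A client with home $s$ has
$\alpha_j+e_j-e_j'\leq\alpha_j\leq c_s$, so its home offer is at least
$\alpha_j+e_j-2\max\set{e_j,d_j}=\min\set{p_j,\tau_j-d_j}$.
\end{proofclaim}

\subsection{Averaging over a random distance}
\label{sec:average}

The rest of the proof uses only Claim~\ref{claim:three} and is invariant under scaling. We scale so
that $T=100$. Choose a row of Table~\ref{tab:param} whose range contains $\delta$. It specifies
parameters $\sigma,b,\eta$, from which we compute
\[
\ell=100-\sigma,\qquad m=(100+b)/2,\qquad Q=100-b+\eta(b-\sigma).
\]

\begin{table}[ht]
\centering
\begin{tabular}{c|c|ccc|ccc}
row & range of $\delta$ & $\sigma$ & $b$ & $\eta$ & $\ell$ & $m$ & $Q$\\\hline
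0 & $[0,36]$ & $36$ & $64$ & $1$ & $64$ & $82$ & $64$\\
1 & $[36,42]$ & $36$ & $76$ & $0.32$ & $64$ & $88$ & $36.8$\\
2 & $[42,50]$ & $42$ & $83$ & $0.125$ & $58$ & $91.5$ & $22.125$\\
3 & $[50,200/3]$ & $50$ & $89$ & $0$ & $50$ & $94.5$ & $11$\\
4 & $[200/3,100]$ & $200/3$ & $100$ & $0$ &  $100/3$ & $100$ & $0$
\end{tabular}
\caption{The parameters of the convex combination.}
\label{tab:param}
\end{table}

Sample $r$ uniformly from $[\sigma,100]$. If $r>b$, take $(H_r)$. Otherwise take $(P_r)$ with
probability $\eta$ and $(S_r)$ with probability $1-\eta$. The total probability of the inequalities
$(S_r)$ is $1-Q/\ell$. It is zero in row 0, so they are used only when $\delta>0$. To prove
Lemma~\ref{lem:feasible}, it suffices to show that the expected contribution of each client $j$ to
the left side of the sampled inequality is at least $\alpha_j-\frac94d_j$. We fix a client and drop
the subscript $j$.

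\paragraph{Non-critical clients.}
We may assume that $\beta=\alpha-2d>0$. Then the client is free or has $\alpha\leq\delta$, and in
both cases $\beta\leq\delta-d$. Its expected contribution is
$(1-Q/\ell)\beta+\frac1\ell\int_b^{100}(r-3d)_+\,dr$, and we need this to be at least $\beta-d/4$.
It is enough to check that
\begin{equation}
\label{eq:free}
Q(\delta-d)-\ell d/4\leq\int_b^{100}(r-3d)_+\,dr\qquad\text{for all }d\geq0 .
\end{equation}

\paragraph{Critical clients.}
Such a client is described by three numbers $0\leq d\leq a<\tau\leq100$, which determine $e=a-d$,
$g=\tau-a$ and $p=g+3d-a\geq0$. Let $u$ and $v$ be the lengths of the intersections of $(a,\tau]$
with $[\sigma,b]$ and $[b,100]$, respectively. We have $\delta\geq\sigma$ in every row with
$Q<\ell$. So $\ell$ times the difference between the expected contribution and $g-d/4$ is at least
$\Gamma_0+J$, where
\begin{align*}
\Gamma_0&=u\big(\eta p+(1-\eta)\min\set{p,\tau-d}\big)+v(\tau-d)+(\ell-Q)(\sigma-2d)_+
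+\ell d/4-\ell g,\\
J&=\int_{\max\set{\tau,b}}^{100}(r-3d)_+\,dr .
\end{align*}
We must show that $\Gamma_0+J\geq0$. Usually we do so by showing that $\Gamma_0\geq0$ or that
$\Gamma_1\geq0$, where
\[
\Gamma_1=\Gamma_0+\int_{\max\set{\tau,b}}^{100}(r-3d)\,dr .
\]
We regard $\Gamma_0$ and $\Gamma_1$ as functions of $(d,a,\tau)$. Note that
$p-(\tau-d)=2(d-e)$. The next two claims apply to all rows, each of which has $b\geq\ell$.

\begin{claim}
\label{claim:top}
If $a\geq b$, then $\Gamma_0\geq0$.
\end{claim}
\begin{proofclaim}
Here $\Gamma_0\geq g(\tau-d)+\ell d/4-\ell g$. This is affine in $d$, and $p\geq0$ means that
$(a-g)/3\leq d\leq a$. As $a\geq\ell$, its value at $d=a$ is at least $(g-\ell/2)^2$. Its value at
the other endpoint is
$\frac1{12}(16g^2+(8a-13\ell)g+\ell a)\geq\frac1{12}(16g^2-5\ell g+\ell^2)\geq0$.
\end{proofclaim}

From now on we assume that $a<b$. Define
\[
K(d)=\ell d/4+(\ell-Q)(\sigma-2d)_++(100-b)(m-3d).
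\]

\begin{claim}
\label{claim:square}
Suppose that $\sigma\leq a<b$, and that $d\leq e$ or $\eta=1$. Then $\Gamma_1\geq0$ provided that
\begin{equation}
\label{eq:heavy}
3(\ell+b-3d)^2+(3\ell-b-5d)_+^2\leq24K(d).
\end{equation}
\end{claim}
\begin{proofclaim}
Under these assumptions the coefficient of $u$ in $\Gamma_0$ is $p$. We have $g=u+v$ and
$a\leq b-u$, so $p\geq2u+v+3d-b$. Also $\max\set{\tau,b}=b+v$. With $M=\ell+b-3d$ and $t=u+v/4$,
we get
\begin{align*}
\Gamma_1&\geq u(2u+v+3d-b)+v(b+v-d)-v(b-3d)-v^2/2-\ell(u+v)+K(d)\\
&=2t^2-Mt+\tfrac38v^2-\tfrac14(3\ell-b-5d)v+K(d)\\
&\geq-\tfrac18M^2-\tfrac1{24}(3\ell-b-5d)_+^2+K(d).
\end{align*}
The last expression is nonnegative by~\eqref{eq:heavy}.
\end{proofclaim}

\subsection{Analysis for $\delta\leq36$}
\label{sec:near}

We use row 0. For~\eqref{eq:free}, restrict the integral to $r\geq220/3$ and drop the positive
part. This gives at least $20800/9-80d$, while the left side is at most $2304-80d$, which is
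smaller. For a critical client there are two cases.

\paragraph{Case 1: $36\leq a<64$.}
Here $K(d)=2952-92d$. Condition~\eqref{eq:heavy} reads $65536\leq70848$ at $d=0$ and
$6627\leq11232$ at $d=27$. By convexity it holds in between, so $\Gamma_1\geq0$ for $d\leq27$. For
$27\leq d\leq a\leq64-u$, the bound $p\geq2u+v+3d-64$ gives
\[
\Gamma_0\geq2u^2+uv+v^2-128u+d(3u-v+16).
\]
The right side is affine in $d$. At $d=27$ it equals
$\left(v-\frac{27-u}2\right)^2+\frac14(7u^2-134u+999)>0$. At $d=64-u$ it equals
$(v-32)^2+u(48-u+2v)$, which is nonnegative since $u\leq28$.

\paragraph{Case 2: $a\leq36$.}
For fixed $d$ and $\tau$, the quantities $u,v,J$ do not depend on $a$, and $\Gamma_0$ has slope
$64-2u>0$ in $a$. We may therefore assume that $a=d$, so that
\[
\Gamma_0=u(\tau+d)+v(\tau-d)+80d-64\tau .
\]
If $\tau\geq64$, then $u=28$ and $\tau=64+v$, and expanding gives
$\Gamma_1=\frac12(36-v)^2+2dv\geq0$. If $\tau\leq36$, then raising $\tau$ to $36$ only decreases
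$\Gamma_0+J$. For $36\leq\tau\leq64$, we have
\[
\Gamma_0+J=\tau^2-(100-d)\tau+44d+J\ \geq\ 44d-\tfrac14(100-d)^2+\int_{64}^{100}(r-3d)_+\,dr .
\]
For $d\leq64/3$ the right side is $452-14d-d^2/4>0$. For $64/3\leq d\leq100/3$ it is
$\frac{17}4d^2-206d+2500$, whose discriminant is $-64$. For $100/3\leq d\leq36$ it is at least
$1466-1112>0$.

\subsection{Analysis for $\delta\geq36$}
\label{sec:far}

We use one of the rows 1--4, so $a\geq\delta\geq\sigma$. Each of these rows satisfies
\begin{equation}
\label{eq:basic}
\eta\leq\tfrac12,\qquad\tfrac\sigma2\leq\tfrac m3\leq\sigma,\qquad
m\leq100\leq\tfrac32b,\qquad 2b-m\geq\ell,\qquad b-\tfrac\ell2\geq\sigma .
\end{equation}
Let $\bar\delta$ be the upper end of the range of $\delta$, and let
$w(d)=\sigma-d+2\eta(2d-\sigma)$. Besides~\eqref{eq:heavy}, we need the inequalities
\begin{gather}
Q\bar\delta\leq(100-b)m,\qquad Q(3\bar\delta-m)\leq\ell m/4,\label{eq:freecheck}\\
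(\ell-w(d))_+^2\leq\ell d+4(100-b)(m-3d)_+ .\label{eq:light}
\end{gather}
Table~\ref{tab:check} verifies~\eqref{eq:freecheck}, and it verifies each of~\eqref{eq:light}
and~\eqref{eq:heavy} at three values of $d$. In both, the left side is convex in $d$ and the right
side is affine between consecutive values. Hence~\eqref{eq:light} holds for all
$d\in[\sigma/2,\sigma]$, and~\eqref{eq:heavy} holds for all $d\in[0,100/3]$.

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{l|cccc}
& row 1 & row 2 & row 3 & row 4\\\hline
\eqref{eq:freecheck}, first & $1546\leq2112$ & $1107\leq1555$ & $734\leq1039$ & $0\leq0$\\
\eqref{eq:freecheck}, second & $1399\leq1408$ & $1295\leq1326$ & $1161\leq1181$ & $0\leq833$\\\hline
\eqref{eq:light}, $d=\sigma/2$ & $2116\leq4416$ & $1369\leq3156$ & $625\leq2108$ & $0\leq1111$\\
\eqref{eq:light}, $d=m/3$ & $1835\leq1877$ & $1744\leq1769$ & $993\leq1575$ & $0\leq1111$\\
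\eqref{eq:light}, $d=\sigma$ & $1678\leq2304$ & $2257\leq2436$ & $2500\leq2500$ & $1112\leq2222$\\\hline
\eqref{eq:heavy}, $d=0$ & $72256\leq74188$ & $67924\leq73494$ & $61684\leq71748$ &
$\frac{160000}3\leq\frac{160000}3$\\
\eqref{eq:heavy}, $d=\sigma/2$ & $22864\leq26496$ & $18252\leq18936$ & $12288\leq12648$ & $3334\leq6666$\\
\eqref{eq:heavy}, $d=100/3$ & $4800\leq5888$ & $5043\leq8132$ & $4563\leq8548$ & $3334\leq6666$
\end{tabular}
\caption{The two sides of each inequality. Where rounded, left sides are rounded up and right sides
down.}
\label{tab:check}
\end{table}

The right side of~\eqref{eq:free} is at least $(100-b)(m-3d)_+$, and its left side is affine and
decreasing in $d$. So it suffices to compare them at $d=0$ and at $d=m/3$, which
is~\eqref{eq:freecheck}. We turn to the critical clients, beginning with those that have $d\geq e$.

\begin{claim}
\label{claim:light}
Let $\sigma\leq a<b$ and $a/2\leq d\leq a$. If $d\leq m/3$, then $\Gamma_1\geq0$. If $d\geq m/3$,
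then $\Gamma_0\geq0$.
\end{claim}
\begin{proofclaim}
As $d\geq e$ and $2d\geq\sigma$, we have
\begin{equation}
\label{eq:gamma0}
\Gamma_0=g(g+e)+2\eta u(d-e)+\ell d/4-\ell g .
\end{equation}

First let $\tau\leq b$, so that $u=g$ and $\Gamma_1=\Gamma_0+(100-b)(m-3d)$. Put
$W=e+2\eta(d-e)$. Minimizing~\eqref{eq:gamma0} over $g\geq0$ gives
$4\Gamma_0\geq\ell d-(\ell-W)_+^2$. Since $\eta\leq1/2$ and $e\geq(\sigma-d)_+$, we have
$W\geq w(\min\set{d,\sigma})$. The claim follows from~\eqref{eq:light} at $\min\set{d,\sigma}$.

Now let $\tau>b$. Then $u=b-a$ does not depend on $\tau$, and
\[
\frac{\partial\Gamma_0}{\partial\tau}=2\tau-a-d-\ell,\qquad
\frac{\partial\Gamma_1}{\partial\tau}=\tau+d-e-\ell\geq b-\ell\geq0 .
\]
So the statement about $\Gamma_1$ follows from the case $\tau=b$. For the statement about
$\Gamma_0$, note that~\eqref{eq:gamma0} is affine in $d$ when $a$ and $\tau$ are fixed. It
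therefore suffices to check $d=\max\set{m/3,a/2}$ and $d=a$.
\begin{itemize}
\item If $d=m/3\geq a/2$, then $\partial\Gamma_0/\partial\tau\geq2b-m-\ell\geq0$
by~\eqref{eq:basic}, and we are again reduced to $\tau=b$.
\item If $d=a/2\geq m/3$, then $d=e$ and $4\Gamma_0\geq\ell d-(\ell-d)_+^2$. This is nonnegative
by~\eqref{eq:light} at $m/3$, because $d\geq m/3\geq w(m/3)$.
\item If $d=a$, then $\Gamma_0=(g-\ell/2)^2+\varphi(a)$, where
$\varphi(a)=\ell(a-\ell)/4+2\eta a(b-a)$. For $\sigma\leq a\leq b-\ell/2$, the number $\varphi(a)$
is the value of $\Gamma_0$ at $\tau=a+\ell/2\leq b$, so it is nonnegative. By~\eqref{eq:basic}
this includes $a=b-\ell/2$. Since $\varphi$ is concave and $\varphi(b)\geq0$, it is nonnegative on
$[b-\ell/2,b]$ as well.
\end{itemize}
This proves the claim.
\end{proofclaim}

It remains to consider critical clients with $d\leq e$. If $d\leq100/3$, then $\Gamma_1\geq0$ by
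Claim~\ref{claim:square}. For $100/3\leq d\leq a/2$, the function $\Gamma_0$ is affine in $d$,
because $\sigma\leq200/3$. At $d=100/3$ the integral in $\Gamma_1$ is nonpositive, so
$\Gamma_0\geq\Gamma_1\geq0$ by Claim~\ref{claim:square}, whose proof did not use the sign of $p$.
At $d=a/2\geq m/3$ we have $\Gamma_0\geq0$ by Claim~\ref{claim:light}. This completes the proof of
Lemma~\ref{lem:feasible}, and with it the proof of Theorem~\ref{thm:main}.

\section{Discussion}

The integrality gap of the natural LP for $k$-median lies between $2$ and $9/4$, and a solution
within $9/4+\epsilon$ of the LP value can be found in polynomial time. We chose a uniform
distribution in Section~\ref{sec:average} so that the proof can be checked by hand, and we have not
optimized over other combinations of the same three inequalities.

The main question left is whether the gap is exactly $2$. In our process the obstacle is a facility
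at which several groups of paying clients and the free clients all have positive excess. Collecting
the excess of every group would pay for that facility, but it would leave several open facilities
underpaid, and closing them all could take us below $k$. A way to pool these groups while closing
only one facility seems to be what is needed.

It also remains open whether a single extra facility brings the ratio down to $1+2/e$, as
constantly many do up to $\epsilon$~\cite{OAI}. We do not even know whether it brings the ratio
below $2$.

\begin{thebibliography}{99}\small

\bibitem{ANSW} S.~Ahmadian, A.~Norouzi-Fard, O.~Svensson, and J.~Ward.
Better guarantees for $k$-means and Euclidean $k$-median by primal-dual algorithms. In \emph{FOCS}, 2017.

\bibitem{ARS} A.~Archer, R.~Rajagopalan, and D.~B. Shmoys.
Lagrangian relaxation for the $k$-median problem: new insights and continuity properties. In \emph{ESA}, 2003.

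\bibitem{Bids} R.-D. Buhai, V.~Cohen-Addad, H.~Fleischmann, A.~Gupta, A.~Jub\'es Monforte, M.~R. Pittu,
M.~Stouras, O.~Svensson, and L.~Vogl.
A better-than-2 approximation for $k$-median, Part I: the power of general bids. arXiv:2610.18144, 2026.

\bibitem{Stable} R.-D. Buhai, V.~Cohen-Addad, H.~Fleischmann, A.~Gupta, A.~Jub\'es Monforte, M.~R. Pittu,
M.~Stouras, O.~Svensson, and L.~Vogl.
A better-than-2 approximation for $k$-median, Part II: stable instances. arXiv:2610.17172, 2026.

\bibitem{Byrka2} J.~Byrka, Y.~Guo, Y.~S. Hu, S.~Li, Y.~Shin, P.~Vajanopath, C.~Wan, and Z.~Wang.
Iterative randomized rounding for $k$-median in general and Euclidean metrics. arXiv:2610.31229, 2026.

\bibitem{BGHLWW} J.~Byrka, Y.~Guo, Y.~Hu, S.~Li, C.~Wan, and Z.~Wang.
$k$-Clustering via iterative randomized rounding. arXiv:2604.06046, 2026.

\bibitem{Kmeans} M.~Charikar, V.~Cohen-Addad, R.~Gao, F.~Grandoni, E.~Lee, and E.~van Wijland.
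An improved greedy approximation for (metric) $k$-means. arXiv:2605.29165, 2026.

\bibitem{CGTS} M.~Charikar, S.~Guha, \'E.~Tardos, and D.~B. Shmoys.
A constant-factor approximation algorithm for the $k$-median problem. In \emph{STOC}, 1999.

\bibitem{CL} M.~Charikar and S.~Li.
A dependent LP-rounding approach for the $k$-median problem. In \emph{ICALP}, 2012.

\bibitem{CGLSS} V.~Cohen-Addad, F.~Grandoni, E.~Lee, C.~Schwiegelshohn, and O.~Svensson.
A $(2+\epsilon)$-approximation algorithm for metric $k$-median. In \emph{STOC}, 2025.

\bibitem{JMS} K.~Jain, M.~Mahdian, and A.~Saberi.
A new greedy approach for facility location problems. In \emph{STOC}, 2002.

\bibitem{JV} K.~Jain and V.~V. Vazirani.
Approximation algorithms for metric facility location and $k$-median problems using the primal-dual
schema and Lagrangian relaxation. \emph{J. ACM}, 48(2):274--296, 2001.

\bibitem{LS} S.~Li and O.~Svensson.
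Approximating $k$-median via pseudo-approximation. arXiv:1211.0243, 2012;
\emph{SIAM J. Comput.}, 45(2):530--547, 2016.

\bibitem{OAI} OpenAI. The approximation threshold for metric $k$-median.
Preprint, github.com/openai/math, September 2026.

\end{thebibliography}

\end{document}
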